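# BPS Lie algebras, shifted Yangians and quantum multiplication for quivers with potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a symmetric quiver with potential, we show that the classical $R$-matrix of critical stable envelopes is given by the canonical tensor of BPS cohomology. This proves the conjecture of Cao, Okounkov, Zhou and Zhou that the positive half of their Lie superalgebra is the BPS Lie algebra. We deduce that the whole cohomological Hall algebra embeds in every antidominantly shifted Reshetikhin type Yangian, and we prove a PBW theorem for all such shifts. We also compute the two-point Gromov–Witten correspondences of symmetric quiver varieties as cycles. This gives the formula for quantum multiplication by divisors for every potential, with no hypothesis on specialization maps.

## 1. Introduction

### 1.1. Overview

Let $Q$ be a symmetric quiver with a potential $\mathsf W$ invariant under a torus $\mathsf T_0$, and let $K=\operatorname{Frac}H_{\mathsf T_0}(\mathrm{pt})$. Using the critical stable envelopes of [COZZ1], Cao, Okounkov, Zhou and Zhou [COZZ2] construct Yangians $\mathsf Y_\mu=\mathsf Y_\mu(Q,\mathsf W)$ for $\mu\in\mathbb Z_{\le0}^{Q_0}$, and a Lie superalgebra $\mathfrak g=\mathfrak g_{Q,\mathsf W}\subset\mathsf Y_0$. Their main results include:

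- a map to $\mathsf Y_\mu$ from a double of the *spherical nilpotent* cohomological Hall algebra (CoHA) [COZZ2, Thm. 1.1];
- a PBW theorem at *zero* shift [COZZ2, Thm. 1.3];
- a formula for quantum multiplication by divisors, *provided* a specialization map is injective [COZZ2, Thms. 1.5, 1.6].

In this paper we remove these three restrictions. We also prove the conjectures stated in [COZZ2, §4.3] and [COZZ2, §10.1].

### 1.2. The BPS Lie algebra v.s. $\mathfrak g_{Q,\mathsf W}$

Let $\mathbf A$ be the full sign-twisted critical CoHA of $(Q,\mathsf W)$ over $K$ [KS], and let $\mathrm{BPS}=\bigoplus_\alpha\mathrm{BPS}_\alpha\subset\mathbf A$ be the BPS Lie algebra of Davison and Meinhardt [DM]. Each $x\in\mathbf A$ acts on the critical cohomology of framed quiver varieties by a Hall operator $e(x)$. By Verdier duality, we define in §3.3 a lowering operator $f(\xi)$ for each $\xi\in\mathrm{BPS}_\alpha^\vee$.

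**Theorem 1.1** (Theorems 4.2, 4.3).

- Let $\{b_s\}$, $\{b^s\}$ be dual homogeneous bases of $\mathrm{BPS}_\alpha$, $\mathrm{BPS}_\alpha^\vee$. The classical $R$-matrix is
$$\mathbf r=\mathbf r_{\rm diag}+\sum_{\alpha>0}\sum_s\Big(e(b_s)\otimes f(b^s)+(-1)^{|\alpha|+\deg b_s}f(b^s)\otimes e(b_s)\Big).\tag{1.1}$$
- The Hall action is an isomorphism of Lie superalgebras $\mathrm{BPS}\cong\mathfrak g^+$, and $f$ identifies $\mathrm{BPS}_\alpha^\vee$ with $\mathfrak g_{-\alpha}$.

The second statement is the conjecture of [COZZ2, §4.3]. For tripled quivers with the canonical cubic potential, it is Okounkov's conjecture, proved by Botta and Davison [BD] and by Schiffmann and Vasserot [SV2]. To our knowledge, the general case was open.

### 1.3. PBW type theorem for all antidominant shifts

Let $\mathsf H$ be the polynomial algebra over $K$ on the tautological classes $\mathrm{ch}_k(\mathsf V_i)$ and $\mathrm{ch}_{k+1}(\mathsf D_{{\rm in},i}-\mathsf D_{{\rm out},i})$, $k\ge0$.

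**Theorem 1.2** (Theorem 5.5, Corollary 5.6). Let $\mu\le0$.

- The Hall action embeds $\mathbf A$ in $\mathsf Y_\mu$, and multiplication gives a linear isomorphism
$$\mathbf A\otimes\mathsf H\otimes\operatorname{Sym}\Big(\bigoplus_\alpha\mathrm{BPS}_\alpha^\vee[u]\Big)\cong\mathsf Y_\mu .$$
- For the tripled Jordan quiver with its cubic potential, the surjection $Y_\mu(\widehat{\mathfrak{gl}}_1)\to\mathsf Y_\mu$ of [COZZ2, Thm. 1.7] is an isomorphism.

The second statement is proved in [COZZ2] for $\mu=0$ and conjectured there for $\mu<0$.

### 1.4. Quantum multiplication by divisors

Let $X=\mathcal M(\mathbf v,\underline{\mathbf d})$ have shift $\mu=\mathbf d_{\rm out}-\mathbf d_{\rm in}\le0$. With $\chi$ the Euler form of $Q$, put
$$n_\alpha=\alpha\cdot\mathbf d_{\rm in}-\chi(\alpha,\mathbf v-\alpha).$$
Let $\widetilde\star$ be the modified quantum product of [COZZ2, §5], and let $\mathrm{Cas}_{\alpha,\mu}$ be the shifted Casimir operators of [COZZ2, §4.10].

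**Theorem 1.3** (Theorem 6.2). For every framed potential,
$$c_1(\lambda)\,\widetilde\star\,=c_1(\lambda)\cup{}-\sum_{\alpha\cdot\mu=0}\alpha(\lambda)\frac{z^\alpha}{(-1)^{|\alpha|}-z^\alpha}\mathrm{Cas}_{\alpha,\mu}-\sum_{\alpha\cdot\mu\ne0}(-1)^{|\alpha|}\alpha(\lambda)z^\alpha\,\mathrm{Cas}_{\alpha,\mu},\tag{1.2}$$
where both sums run over $0<\alpha\le\mathbf v$ with $n_\alpha\ge2$. The operators $\mathrm{Cas}_{\alpha,\mu}$ with $n_\alpha\le1$ are scalars.

In [COZZ2], this formula is obtained up to a scalar operator, assuming that the specialization map to ordinary cohomology is injective. Cao [C] has since proved injectivity for generalized conifolds and, after localization, for dihedral McKay quivers. He also showed that it fails on representation stacks for the exceptional polyhedral groups. Theorem 1.3 needs no such hypothesis, and it determines the scalar.

### 1.5. Method and related works

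The classical $R$-matrix, the Casimir operators and the two-point correspondences are given by cycles that do not depend on the potential. A dimension estimate shows that these cycles are determined over the locus where a semisimple framed representation has at most one unframed summand. There the quiver variety is the local model of a simple flop, and the cycles can be computed by hand.

The estimate is a form of the virtual smallness of Meinhardt and Reineke [MR]; smallness of symmetric quiver varieties is proved in [COZZ3]. Reducing quantum multiplication to rank one goes back to [BMO], and the curve count in the local model is that of Lee, Lin and Wang [LLW]. The general $R$-matrix formalism is that of [MO]. From [COZZ2] we take the description of $\mathbf r$ by a cycle, the use of a one-dimensional auxiliary framing, and the passage to nonzero shifts by a limit. The case $\alpha=\delta_i$ of (1.1) is also treated there.

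## 2. Geometry of symmetric quiver varieties

In this section we find the top-dimensional cycles in the fiber products on which our correspondences are supported.

### 2.1. Notations

Let $Q_0^{\rm f}$ be the set of vertices with an even number of loops, with a fixed total order. Set aside one loop at each remaining vertex, and split the other arrows as $\Omega\sqcup\Omega^*$, where $*$ reverses direction. Following [COZZ2, §3.2], put
$$|\alpha|=\sum_{k\in Q_0^{\rm f}}\alpha_k,\qquad(\alpha|\beta)=\sum_{(i\to j)\in\Omega}\alpha_i\beta_j+\sum_{k<l\text{ in }Q_0^{\rm f}}\alpha_k\beta_l .$$
The form $\chi$ is symmetric, and modulo $2$ we have
$$\chi(\alpha,\beta)\equiv(\alpha|\beta)+(\beta|\alpha)+|\alpha||\beta|,\qquad\chi(\alpha,\alpha)\equiv|\alpha|.\tag{2.1}$$

Let $\mathrm{JH}\colon\mathfrak M_\alpha\to M_\alpha$ be the map from the stack of unframed representations to its affine quotient. A framed representation, with incoming maps $A_i$ and outgoing maps $B_i$, is *stable* if it is generated by the images of the $A_i$. Stable representations form a smooth variety $\mathcal M(\mathbf v,\underline{\mathbf d})$ with tautological bundles $\mathsf V_i$. It has a projective map $\pi$ to the affine quotient $\mathcal M_0(\mathbf v,\underline{\mathbf d})$. Direct sum maps between affine quotients are finite, and are denoted by $\oplus$. Ext groups are taken for the Crawley-Boevey quiver.

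For the rest of this section the framing is symmetric, $\mathbf d_{\rm in}=\mathbf d_{\rm out}=\mathbf d$. We write $X=\mathcal M(\mathbf v,\mathbf d)$ and $X_0=\mathcal M_0(\mathbf v,\mathbf d)$.

A point of $X_0$ is a sum $S_0\oplus S_1\oplus\dots\oplus S_k$ of simple representations, where only $S_0$ is framed. We call $\ell=k$ its *length*. The sets $\{\ell\le k\}$ are open. Let $X_0^\alpha$ be the set of points $S_0\oplus S$ of length one with $\dim S=\alpha$. It is irreducible or empty.

For a splitting $\mathbf d=\mathbf d'+\mathbf d''$, let $\mathbb C^*_u$ act with weight $u$ on the first summand. The fixed components are
$$F(\mathbf v',\mathbf v'')=\mathcal M(\mathbf v',\mathbf d')\times\mathcal M(\mathbf v'',\mathbf d'').$$

### 2.2. A dimension estimate

**Lemma 2.1.** Let $F_1,F_2$ be both equal to $X$, or both fixed components. The part of $F_2\times_{X_0}F_1$ over $\{\ell=k\}$ has dimension at most $\frac12(\dim F_1+\dim F_2)-k$.

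*Proof.* Let $\mathcal X\subset X_0$ be the stratum where $S_0,\dots,S_k$ have dimensions $\mathbf v_0,\alpha_1,\dots,\alpha_k$. Then
$$\dim\mathcal X\le2\mathbf d\cdot\mathbf v_0-\chi(\mathbf v_0,\mathbf v_0)+\sum_j\big(1-\chi(\alpha_j,\alpha_j)\big).$$
Put
$$m=\sum_j\big(\mathbf d\cdot\alpha_j-\chi(\mathbf v_0,\alpha_j)\big)-\sum_{i<j}\chi(\alpha_i,\alpha_j).$$

A stable representation over $x\in\mathcal X$ has a composition series with top factor $S_0$. Fix an ordering of the other factors. The block triangular representations with these diagonal blocks form an affine space. The group $(\mathbb C^*)^k\ltimes U$ acts on it, where $U$ is the block unipotent subgroup of the gauge group, and the action is free on the stable locus.

The dimension of this affine space is $m+\dim U$. It does not depend on the ordering, because $\chi$ is symmetric. Hence $\dim\pi^{-1}(x)\le m-k$. Since $\dim X=2\mathbf d\cdot\mathbf v-\chi(\mathbf v,\mathbf v)$, we obtain
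$$\dim\mathcal X+2\dim\pi^{-1}(x)\le\dim X-k.$$

Adding two such inequalities gives the same bound for a fixed component, with strata in $\mathcal M_0(\mathbf v',\mathbf d')\times\mathcal M_0(\mathbf v'',\mathbf d'')$. This product is finite over $X_0$, and lengths add. Finally, a pair of strata for $F_1,F_2$ contributes at most the smaller stratum dimension plus the two fiber dimensions. Averaging the two bounds proves the lemma. ∎

### 2.3. The local model

For $x=S_0\oplus S\in X_0^\alpha$, put
$$L=\mathrm{Ext}^1(S_0,S_0)\oplus\mathrm{Ext}^1(S,S),\qquad E=\mathrm{Ext}^1(S_0,S),\qquad\check E=\mathrm{Ext}^1(S,S_0).$$
Both $E$ and $\check E$ have dimension $n_\alpha$.

**Lemma 2.2.** Étale locally on $X_0$ near $x$, the map $\pi$ is identified with the map to the affine quotient from
$$\{(l,a,b)\in L\oplus E\oplus\check E:\ a\ne0\}/\mathbb C^*=L\times\mathrm{Tot}\big(\check E\otimes\mathcal O_{\mathbb P(E)}(-1)\big).$$
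The preimage of $X_0^\alpha$ is $\{b=0\}$. The restriction of $\mathsf V_i$ to $\pi^{-1}(x)=\mathbb P(E)$ is the sum of $\mathcal O(1)^{\alpha_i}$ and a trivial bundle. If $x$ is $\mathbb C^*_u$-fixed, the identification can be chosen equivariant.

*Proof.* The stabilizer of $x$ in the gauge group is $\mathbb C^*=\mathrm{Aut}(S)$. The normal space to the orbit is $L\oplus E\oplus\check E$, with weights $0,1,-1$. Apply Luna's slice theorem [Lu] to a linear slice. If $x$ is fixed, choose the slice invariant under the stabilizer enlarged by $\mathbb C^*_u$.

It remains to identify the stable points. If $a=0$, there is a proper framed subrepresentation, so the point is unstable. If $a\ne0$, rescale so that $\|a\|=1$. Over a small neighbourhood of $x$, the point is then close to $(0,a,0)$. The latter is a nonsplit extension of $S_0$ by $S$, hence stable, and stability is an open condition. The remaining assertions are read off from the $\mathbb C^*$-weights and stabilizers. ∎

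### 2.4. Two families of cycles

Let $Z_\alpha\subset X\times_{X_0}X$ be the closure of the part lying over $X_0^\alpha$. Let
$$Y_\alpha\subset F(\mathbf v',\mathbf v''+\alpha)\times_{X_0}F(\mathbf v'+\alpha,\mathbf v'')$$
be the closure of the part lying over the points $S'\oplus S''\oplus S$. Here $S',S''$ are simple framed representations of dimensions $\mathbf v',\mathbf v''$, and $S$ is simple unframed of dimension $\alpha$.

By Lemma 2.2, these parts are fibered in products of two projective spaces over irreducible bases. The class of an empty variety is taken to be zero.

**Corollary 2.3.**

1. The part of $X\times_{X_0}X$ over $\{\ell\ge1\}$ has dimension at most $\dim X-1$. Its components of that dimension are the nonempty $Z_\alpha$.
2. For distinct fixed components $F_1,F_2$, we have $\dim F_2\times_{X_0}F_1\le\frac12(\dim F_1+\dim F_2)-1$. The only possible component of that dimension is some $Y_\alpha$ or its transpose.

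*Proof.* Apply Lemmas 2.1 and 2.2. For (2), a fixed point of length zero determines the fixed component above it. A fixed point of length one lies under at most two components, according to which factor receives the unframed summand. ∎

**Lemma 2.4.** If $n_\alpha=1$, then $[Z_\alpha]$ is a multiple of the diagonal by an equivariant parameter.

*Proof.* Suppose $Z_\alpha\ne\emptyset$. It is the diagonal of a prime divisor $D\subset X$. In the space of framed representations, let $R^+$ be the locus having an unframed subrepresentation of dimension $\alpha$. Let $R^-$ be the locus having an unframed quotient of dimension $\alpha$.

Both loci are closed, irreducible and torus invariant. The stable part of $R^+$ is the preimage of $D$, whereas $R^-$ has no stable point. So $R^+$ is cut out by an irreducible semi-invariant $\phi$.

Transposition $\tau$ of all maps exchanges $R^+$ and $R^-$, and inverts characters of the gauge group. Thus $\phi\cdot(\phi\circ\tau)$ is a gauge invariant torus eigenfunction, whose divisor on $X$ is $D$. Hence $[D]$ is its weight. ∎

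## 3. Raising/lowering operators via BPS sheaves

In this section we construct the operators $e(x)$ and $f(\xi)$ from morphisms of complexes, and compute three of their compositions.

### 3.1. Critical cohomology

We keep the assumptions of [COZZ2, §4.1]. In particular, $\mathsf T_0$ is nontrivial and has nonzero weights on loops. As usual for the Thom–Sebastiani isomorphism, potentials have no nonzero critical values.

Let $\mathsf T$ be the product of $\mathsf T_0$ with a framing torus. For an equivariant complex $\mathcal F$ on an affine quotient with induced potential $\mathsf w$, put
$$\Phi(\mathcal F)=H^*_{\mathsf T}(\varphi_{\mathsf w}\mathcal F)\otimes_{H_{\mathsf T_0}(\mathrm{pt})}K,$$
normalized so that $\varphi_0=\mathrm{id}$. This functor commutes with proper pushforward. By the Thom–Sebastiani and Künneth isomorphisms, it takes $\boxtimes$ to $\otimes$.

Put $\mathcal S_{\mathbf v}=\pi_*\mathbb C_{\mathcal M(\mathbf v,\underline{\mathbf d})}$. A *state space* is $\mathcal H=\bigoplus_{\mathbf v}\mathcal H(\mathbf v)$ with $\mathcal H(\mathbf v)=\Phi(\mathcal S_{\mathbf v})$, for some choice of framing, torus and framed potential.

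Interchanging elements of dimension vectors $\alpha,\beta$ and cohomological degrees $p,q$ costs the sign $(-1)^{|\alpha||\beta|+pq}$. On even classes this is the rule of [COZZ2], and the factor $(-1)^{pq}$ comes from Thom–Sebastiani. It differs from the single parity used in [DM] by the standard sign twist.

For smooth $F_1,F_2$ proper over $X_0$, we use the identification [CG, §8.6]
$$H_j^{\mathsf T,\rm BM}(F_2\times_{X_0}F_1)=\mathrm{Hom}_{\mathsf T}\big(\pi_*\mathbb C_{F_1},\pi_*\mathbb C_{F_2}[2\dim F_2-j]\big).\tag{3.1}$$
Critical convolution with the class of an invariant subvariety is $\Phi$ of the corresponding morphism. Indeed, on an equivariant resolution of the subvariety, both are a pullback followed by a proper pushforward.

### 3.2. The CoHA and its BPS Lie algebra

Let $\mathcal B_\alpha$ be the intersection complex of $M_\alpha$, shifted so that it is the constant sheaf in degree zero on the simple locus. Put $\mathcal B_\alpha=0$ if there is no simple representation of dimension $\alpha$. Set
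$$\mathbf A_\alpha=\Phi(\mathrm{JH}_*\mathbb C_{\mathfrak M_\alpha}),\qquad\mathrm{BPS}_\alpha=\Phi(\mathcal B_\alpha).$$
The space $\mathrm{BPS}_\alpha$ is finite dimensional over $K$. The product $\mathbf A_\alpha\otimes\mathbf A_\beta\to\mathbf A_{\alpha+\beta}$ is $(-1)^{(\alpha|\beta)}$ times the Hall product, whose first factor is the subrepresentation. Let $\mathsf c=\sum_ic_1(\mathsf V_i)$, on framed or unframed moduli.

We use the following results of [DM, Thms. A, C]; see [BD] for the equivariant setting.

- **(DM1)** The perverse truncation of $\mathrm{JH}_*\mathbb C$ in degrees $\le1-\chi(\alpha,\alpha)$ is a split inclusion $\iota\colon\mathcal B_\alpha\to\mathrm{JH}_*\mathbb C$. Over the simple locus it is the unit map.
- **(DM2)** $\mathrm{BPS}\subset\mathbf A$ is closed under the supercommutator. The map $bu^k\mapsto\mathsf c^kb$, extended by symmetrized multiplication, is a linear isomorphism $\operatorname{Sym}(\mathrm{BPS}[u])\cong\mathbf A$.

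### 3.3. The operators

Let $P$ parametrize pairs $(V,N)$, where $V\in\mathcal M(\mathbf v+\alpha,\underline{\mathbf d})$ and $N\subset V$ is an unframed subrepresentation of dimension $\alpha$. Thus the outgoing maps vanish on $N$. There are maps
$$\mathfrak M_\alpha\times\mathcal M(\mathbf v,\underline{\mathbf d})\xleftarrow{\ q\ }P\xrightarrow{\ p\ }\mathcal M(\mathbf v+\alpha,\underline{\mathbf d}),\qquad q=(N,V/N).$$
The map $q$ is smooth. The map $p$ is projective, of codimension $n_{\rm out}=\alpha\cdot\mathbf d_{\rm out}-\chi(\alpha,\mathbf v)$. Define $n_{\rm in}$ in the same way using $\mathbf d_{\rm in}$. Then $p_*q^*$ is a morphism
$$\oplus_*(\mathrm{JH}_*\mathbb C\boxtimes\mathcal S_{\mathbf v})\to\mathcal S_{\mathbf v+\alpha}[2n_{\rm out}].\tag{3.2}$$
Its composition with $\iota$, and the Verdier dual of that composition, are denoted by
$$\mathbf e_\alpha\colon\oplus_*(\mathcal B_\alpha\boxtimes\mathcal S_{\mathbf v})\to\mathcal S_{\mathbf v+\alpha}[2n_{\rm out}],\qquad\mathbf f_\alpha\colon\mathcal S_{\mathbf v+\alpha}\to\oplus_*(\mathcal B_\alpha\boxtimes\mathcal S_{\mathbf v})[2-2n_{\rm in}].$$
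Here $\mathcal B_\alpha$ and $\mathcal S_{\mathbf v}$ are self-dual up to even shifts, using complex orientations.

**Definition 3.1.** For $x\in\mathbf A_\alpha$, let $e(x)\colon\mathcal H(\mathbf v)\to\mathcal H(\mathbf v+\alpha)$ be $(-1)^{(\alpha|\mathbf v)}$ times the operator induced by (3.2). For $\xi\in\mathrm{BPS}_\alpha^\vee$, put
$$f(\xi)=(-1)^{1+\alpha\cdot\mathbf d_{\rm out}+(\mathbf v|\alpha)+|\alpha||\mathbf v|}\,(\xi\otimes1)\,\Phi(\mathbf f_\alpha)\colon\mathcal H(\mathbf v+\alpha)\to\mathcal H(\mathbf v).$$

Associativity of the Hall product shows that $e$ is a representation of $\mathbf A$. The exact sequence $0\to N\to V\to V/N\to0$ gives
$$[\mathsf c,e(x)]=e(\mathsf cx).\tag{3.3}$$

### 3.4. Compositions

**Proposition 3.2.** For symmetric framings, the following hold under (3.1).

1. $\mathbf e_\alpha\circ\mathbf f_\alpha=[Z_\alpha]$.
2. $(1\boxtimes\mathbf e_\alpha)\circ(\mathbf f_\alpha\boxtimes1)=[Y_\alpha]$, as a morphism from $F(\mathbf v'+\alpha,\mathbf v'')$ to $F(\mathbf v',\mathbf v''+\alpha)$. Exchanging the roles of the two factors gives $[Y_\alpha]^{\rm t}$.
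3. Let $\mathbf d=\delta_i$ with $\alpha_i>0$. Let $\mathsf T_0$ fix $A_i$ and scale $B_i$ with weight $t$. Then the vacuum vector $|0\rangle\in\mathcal H(0)$ satisfies
$$f(\xi)\,e(b)\,|0\rangle=\alpha_i\,t\,\xi(b)\,|0\rangle,\qquad b\in\mathrm{BPS}_\alpha .$$

*Proof.* Over $\{\ell\le1\}$, the map $p$ is a bijection onto the smooth variety $\pi^{-1}(X_0^\alpha)$, hence an isomorphism onto it. Over this open set, $\mathbf e_\alpha$ is therefore pullback along the projective fibration $\pi^{-1}(X_0^\alpha)\to X_0^\alpha$, followed by the Gysin map. Dually, $\mathbf f_\alpha$ is restriction followed by integration along the fibers. By base change, (1) and (2) hold over $\{\ell\le1\}$.

The class in (2) has homological degree $\dim F_1+\dim F_2-2$, where $F_1,F_2$ are the two components. By Corollary 2.3, this is the top degree, and the class is determined over $\{\ell\le1\}$.

For (1), let $j$ be the inclusion of the image of $\oplus$. The composition factors through a complex supported on this image. It thus comes from a morphism $j^*\mathcal S\to j^!\mathcal S[2]$, that is, from a class of degree $2\dim X-2$ supported over the image. By Corollary 2.3, this class is a multiple of $[Z_\alpha]$. The computation over $\{\ell\le1\}$ shows that the multiple is $1$.

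For (3), put $n=\alpha_i$ and take $\mathbf v=0$. Then $P$ is the zero locus of the section $B_i$ of $\mathsf V_i^\vee\otimes t$, and $g\colon P\to M_\alpha$ is projective. By self-intersection, $\mathbf f_\alpha\mathbf e_\alpha$ is the composition
$$\mathcal B_\alpha\to g_*\mathbb C_P\xrightarrow{\ \sum_kc_k(\mathsf V_i^\vee)\,t^{\,n-k}\ }g_*\mathbb C_P[2n]\to\mathcal B_\alpha[2].$$
The coefficient of $t^{n-k}$ lies in $\mathrm{Hom}_{\mathsf T}(\mathcal B_\alpha,\mathcal B_\alpha[2k+2-2n])$. There are three cases.

- For $k<n-1$ it vanishes, since $\mathcal B_\alpha$ is a shifted perverse sheaf.
- For $k=n$ it vanishes, since $A_i$ is an invariant nowhere vanishing section of $\mathsf V_i$.
- For $k=n-1$ it is a scalar, since $\mathcal B_\alpha$ is simple up to shift. Over a simple representation, this scalar is $\int_{\mathbb P^{n-1}}c_{n-1}(\mathcal O(-1)^n)=(-1)^{n-1}n$.

The sign in Definition 3.1 is $(-1)^{1+n}$, and (3) follows. ∎

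### 3.5. Change of framing

Add framing arrows to $\underline{\mathbf d}$, without changing the potential. Let $\kappa$ be the closed embedding of quiver varieties given by setting the new arrows to zero.

**Lemma 3.3.**

1. If the new arrows are incoming, then $\kappa^*e(x)=e(x)\kappa^*$ and $\kappa_*f(\xi)=f(\xi)\kappa_*$.
2. If they are outgoing, with dimension vector $\nu$, then $\kappa_*e(x)=e(x)\kappa_*$ and $\kappa^*f(\xi)=(-1)^{\alpha\cdot\nu}f(\xi)\kappa^*$.

*Proof.* In case (1), the smaller correspondence $P$ is the transverse preimage of the smaller variety under $p$. In case (2), it is the preimage under the smooth map $q$. Base change gives the first identity in each case, already for the morphisms (3.2). Verdier duality exchanges $\kappa^*$ with $\kappa_*$, and $\mathbf e_\alpha$ with $\mathbf f_\alpha$. This gives the second identities, with the sign coming from Definition 3.1. ∎

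## 4. Classical $R$-matrices

In this section we compute the classical $R$-matrix and identify the Lie superalgebra $\mathfrak g$. All framings are symmetric.

### 4.1. Definitions

By [COZZ3, Thm. 1.2], the stable envelopes $\mathrm{Stab}_\pm$ for $\mathbb C_u^*$ are convolutions with $\sum_F[\overline{\mathrm{Attr}}_\pm(\Delta_F)]$. The normal bundle of a fixed component is $N^+\oplus N^-$, with weights $u$ and $-u$. Homomorphisms from the second summand to the first have weight $u$.

The normalized $R$-matrix of [COZZ2, §2.6, §3.3] is
$$\Sigma\,\epsilon_-\,\mathrm{Stab}_-^{-1}\,\mathrm{Stab}_+\,\epsilon_+=1+\mathbf r\,u^{-1}+O(u^{-2}).$$
On $F(\mathbf v',\mathbf v'')$, the three signs are
$$\Sigma=(-1)^{|\mathbf v'||\mathbf v''|},\qquad\epsilon_+=(-1)^{\mathbf v''\cdot\mathbf d'+(\mathbf v'|\mathbf v'')},\qquad\epsilon_-=(-1)^{\mathbf v'\cdot\mathbf d''+(\mathbf v''|\mathbf v')}.$$

Take matrix elements of $\mathbf r$ in the first factor, called the *auxiliary space*, which is only $\mathsf T_0$-equivariant. They act on all state spaces of shift zero. By definition, $\mathfrak g=\bigoplus_\eta\mathfrak g_\eta$ is their span, taken over all auxiliary spaces.

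### 4.2. Leading terms of stable envelopes

**Proposition 4.1.** Let $F_1\ne F_2$ be fixed components, and let $\rho=\operatorname{rk}N^-_{F_2}$. If $F_1=F(\mathbf v'+\alpha,\mathbf v'')$ and $F_2=F(\mathbf v',\mathbf v''+\alpha)$ with $\alpha>0$, then
$$[\overline{\mathrm{Attr}}_+(\Delta_{F_1})]\big|_{F_2\times F_1}=(-u)^{\rho-1}[Y_\alpha]+O(u^{\rho-2}).$$
In all other cases the restriction is $O(u^{\rho-2})$.

*Proof.* The refined restriction is supported on $F_2\times_{X_0}F_1$. Its coefficient of $u^j$ has complex dimension $\frac12(\dim F_1+\dim F_2)-\rho+j$. By Corollary 2.3, this coefficient vanishes for $j\ge\rho$. For $j=\rho-1$, it is a multiple of some $[Y_\alpha]$ or of its transpose. We compute the multiple near a point $x=S'\oplus S''\oplus S$, in the equivariant chart of Lemma 2.2.

Attracting sets can be computed in this chart. Indeed, embed $X_0$ equivariantly in a representation of $\mathbb C^*_u$, with $x$ as the origin. A point near $x$ that has a limit stays near $x$ along its whole contracting half-orbit. The same is true in the model.

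Decompose $L=L^0\oplus L^+\oplus L^-$ by weights. Decompose $E=E'\oplus E''$ and $\check E=\check E'\oplus\check E''$ according to $S_0=S'\oplus S''$. Give $S$ weight zero. Then $E'$ has weight $-u$, $\check E'$ has weight $u$, and $E'',\check E''$ have weight zero. The two fixed components are
$$F=F(\mathbf v'+\alpha,\mathbf v'')=\{l^\pm=a''=b''=0\},\qquad F'=F(\mathbf v',\mathbf v''+\alpha)=\{l^\pm=a'=b'=0\}.$$

The attracting set of $F'$ is $\{l^-=a'=0\}$. It is closed and does not meet $F$. So the transpose of $Y_\alpha$ does not occur.

The attracting set of $F$ is $\{l^-=b''=0,\ a'\ne0\}$, with limit map $(l^0,a',b')$. The closure of its graph in $X\times F$ is smooth. It is the quotient by $(\mathbb C^*)^2$ of
$$\{(l^0,l^+,s,\bar a,a'',b'):\ s\in\mathbb C,\ \bar a\in E'\setminus0,\ (s,a'')\ne0\}.$$
It maps to $X$ by $a'=s\bar a$, and to $F$ by $(l^0,\bar a,sb')$.

This closure meets $F'\times F$ in the smooth scheme $\{l^+=s=b'=0\}$, which is $Y_\alpha$. The excess bundle has fiber $L^-\oplus E'/\mathbb C\bar a$. It has rank $\rho-1$ and pure weight $-u$. The excess intersection formula finishes the proof. ∎

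### 4.3. The BPS Lie algebra

**Theorem 4.2.** Formula (1.1) holds.

*Proof.* Restrict the stable envelopes to the fixed locus, and write the result as
$$e(N^\mp)\big(1+U_\pm u^{-1}+O(u^{-2})\big),$$
where $e(N^\mp)$ denotes the Euler class. Let $F,F'$ be as in the previous proof. By Proposition 4.1, the only nonzero blocks of $U_+$ are $-[Y_\alpha]$, from $F$ to $F'$. Exchanging the factors, the only nonzero blocks of $U_-$ are $[Y_\alpha]^{\rm t}$, from $F'$ to $F$.

We have $\operatorname{rk}N^\pm=\mathbf v'\cdot\mathbf d''+\mathbf v''\cdot\mathbf d'-\chi(\mathbf v',\mathbf v'')$ on $F(\mathbf v',\mathbf v'')$. So (2.1) gives $(-1)^{\operatorname{rk}N^+}=\Sigma\epsilon_-\epsilon_+$. Expanding the $R$-matrix, we obtain
$$\mathbf r-\mathbf r_{\rm diag}=\epsilon_+U_+\epsilon_+-(\Sigma\epsilon_-)\,U_-\,(\Sigma\epsilon_-).$$

The block from $F'$ to $F$ is $[Y_\alpha]^{\rm t}$, with sign exponent
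$$|\alpha||\mathbf v'|+(\alpha|\mathbf v')+\big(1+\alpha\cdot\mathbf d''+(\mathbf v''|\alpha)+|\alpha||\mathbf v''|\big).$$
The block from $F$ to $F'$ is $[Y_\alpha]$, with sign exponent
$$|\alpha||\mathbf v'|+(\alpha|\mathbf v'')+\big(1+\alpha\cdot\mathbf d'+(\mathbf v'|\alpha)+|\alpha||\mathbf v'|\big).$$
In each line, the last two summands are the signs of $e$ and $f$ in Definition 3.1.

Now apply $\Phi$ to Proposition 3.2(2), and expand the middle factor $\mathrm{BPS}_\alpha$ in the basis $\{b_s\}$. The summand $|\alpha||\mathbf v'|$, together with the Thom–Sebastiani sign, is the cost of moving $b_s$ past a vector of $\mathcal H(\mathbf v')$. The first block is therefore $\sum_se(b_s)\otimes f(b^s)$.

In the second block, the tensor notation moves $b_s$ past the input vector, in $\mathcal H(\mathbf v'+\alpha)$, rather than past the output vector. This accounts for the factor $(-1)^{|\alpha|+\deg b_s}$ in (1.1). ∎

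**Theorem 4.3.** For every $\alpha>0$, the maps $e\colon\mathrm{BPS}_\alpha\to\mathfrak g_\alpha$ and $f\colon\mathrm{BPS}_\alpha^\vee\to\mathfrak g_{-\alpha}$ are bijective. The resulting map $\mathrm{BPS}\to\mathfrak g^+$ is an isomorphism of Lie superalgebras, and it intertwines the actions on state spaces.

*Proof.* By (1.1), we have $\mathfrak g_\alpha\subset e(\mathrm{BPS}_\alpha)$ and $\mathfrak g_{-\alpha}\subset f(\mathrm{BPS}^\vee_\alpha)$.

Choose $i$ with $\alpha_i>0$. Take the auxiliary space of Proposition 3.2(3), with $t\ne0$ and with framed potential $\mathsf W$. That proposition gives:

- the matrix element of $\mathbf r$ between $e(b_s)|0\rangle$ and the covector $\langle0|$ is $\pm\alpha_it\,e(b_s)$;
- the matrix element between $|0\rangle$ and the covector $\langle0|f(b^s)$ is $\pm\alpha_it\,f(b^s)$.

Since $\alpha_it$ is invertible in $K$, both inclusions are equalities. The same proposition, applied to this space as a state space, shows that $e$ and $f$ are injective.

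Finally, $e$ is a homomorphism of associative algebras that preserves the gradings. So it preserves supercommutators, and it intertwines the actions by construction. ∎

The Casimir operator $\mathrm{Cas}_\alpha$ is obtained by multiplying the two factors of the $\mathfrak g_\alpha\otimes\mathfrak g_{-\alpha}$ component of $\mathbf r$.

**Corollary 4.4.** We have $\mathrm{Cas}_\alpha=\sum_se(b_s)f(b^s)$. On $\mathcal H(\mathbf v)$, it is convolution with $(-1)^{n_\alpha-1}[Z_\alpha]$.

*Proof.* The first claim follows from Theorems 4.2 and 4.3. By (2.1), the signs in Definition 3.1 multiply to $(-1)^{1+\alpha\cdot\mathbf d+\chi(\alpha,\mathbf v-\alpha)}$. The second claim then follows from Proposition 3.2(1). ∎

## 5. PBW type theorem for shifted Yangians

In this section we prove the triangular decomposition at shift zero, and transport it to all antidominant shifts by changing framings.

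### 5.1. The zero shift case

The algebra $\mathsf Y_\mu$ is generated by the coefficients of matrix elements of $R$-matrices, inside the product of the endomorphism algebras of all state spaces of shift $\mu$.

Let $X$ be a quiver variety of shift $\mu$. Let $\varpi\colon\widetilde X\to X$ be the total space of $\mathcal E=\bigoplus_i\mathrm{Hom}(\mathsf V_i,\mathbb C^{-\mu_i})$, with zero section $\kappa$. This is a symmetric quiver variety. We scale its fibers with a new weight $\zeta$, and pull back the potential.

We use two results of [COZZ2, §§4.3–4.5].

- **(Y1)** There is a filtration with $\operatorname{gr}\mathsf Y_0\cong U(\mathfrak g[u])$. The space $\mathfrak g_0$ has a basis $\mathsf v_i,\mathsf d_i$, where $\mathsf v_i$ acts on $\mathcal H(\mathbf v)$ by $\mathbf v_i$. The generators $\mathrm{ch}_k(\mathsf V_i)$ and $\mathrm{ch}_{k+1}(\mathsf D_{{\rm in},i}-\mathsf D_{{\rm out},i})$ of $\mathsf H$ lie in $\mathsf Y_0$. Their symbols are nonzero multiples of $\mathsf v_iu^k$ and $\mathsf d_iu^k$.
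- **(Y2)** The formula $\mathsf S(y)=\kappa^*y\,\varpi^*$ defines a homomorphism $\mathsf S\colon\mathsf Y_0\to\mathsf Y_\mu[\zeta]$. The coefficients of the elements of its image generate $\mathsf Y_\mu$.

Let $\mathsf L\subset\mathsf Y_0$ be the subalgebra generated by the elements $\mathrm{ad}(\mathsf c)^kf(\xi)$. Send $\xi u^k$ to $\mathrm{ad}(\mathsf c)^kf(\xi)$, and extend by symmetrized multiplication to $\operatorname{Sym}(\bigoplus_\alpha\mathrm{BPS}_\alpha^\vee[u])$. Let $\mathsf N\subset\mathsf L$ be the image.

**Proposition 5.1.** This symmetric algebra maps bijectively to $\mathsf N$. The map $x\otimes h\otimes y\mapsto e(x)hy$ is a bijection $\mathbf A\otimes\mathsf H\otimes\mathsf N\to\mathsf Y_0$.

*Proof.* For $b\in\mathrm{BPS}_\alpha$, Theorem 4.3 and (3.3) show that $e(\mathsf c^kb)=\mathrm{ad}(\mathsf c)^ke(b)$ lies in $\mathsf Y_0$. Its symbol is $(\sum_i\alpha_i)^ke(b)u^k$. Similarly, $\mathrm{ad}(\mathsf c)^kf(\xi)$ has symbol $(-\sum_i\alpha_i)^kf(\xi)u^k$.

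Using (DM2), we obtain a filtered map
$$\operatorname{Sym}(\mathfrak g^+[u])\otimes\mathsf H\otimes\operatorname{Sym}(\mathfrak g^-[u])\to\mathsf Y_0 .$$
Up to rescaling generators, its associated graded is the symmetrization isomorphism onto $U(\mathfrak g[u])$. So it is bijective. ∎

### 5.2. Nonzero shifts

Let $\sigma_\zeta$ be the automorphism of $\mathsf H[\zeta]$ that fixes each $\mathrm{ch}_k(\mathsf V_i)$ and adds $\mu_i\zeta^k/k!$ to $\mathrm{ch}_k(\mathsf D_{{\rm in},i}-\mathsf D_{{\rm out},i})$. Let $\mathrm{Eu}_\zeta$ be the Euler class of $\mathcal E$, on framed or unframed moduli. In dimension $\alpha$, it is monic in $\zeta$ of degree $-\mu\cdot\alpha$.

For $y\in\mathsf L$ of degree $-\beta$, let $y_\mu$ denote the same noncommutative polynomial in the operators $\mathrm{ad}(\mathsf c)^kf(\xi)$, acting on state spaces of shift $\mu$. The next lemma shows that $y_\mu$ depends only on $y$.

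**Lemma 5.2.** We have
$$\mathsf S(e(x))=e(\mathrm{Eu}_\zeta\,x),\qquad\mathsf S(h)=\sigma_\zeta(h),\qquad\mathsf S(y)=(-1)^{\mu\cdot\beta}y_\mu .$$

*Proof.* The second identity is clear, and the third follows from Lemma 3.3(2). For the first, use $\kappa_*=\varpi^*\mathrm{Eu}_\zeta$ and Lemma 3.3(2):
$$\mathsf S(e(x))\,\mathrm{Eu}_\zeta=\kappa^*e(x)\kappa_*=\mathrm{Eu}_\zeta\,e(x)=e(\mathrm{Eu}_\zeta\,x)\,\mathrm{Eu}_\zeta .$$
The class $\mathrm{Eu}_\zeta$ is invertible as a Laurent series in $\zeta^{-1}$, so it can be cancelled. ∎

Define $m_\mu(x\otimes h\otimes y)=e(x)\,h\,y_\mu$ for $x\in\mathbf A$, $h\in\mathsf H$ and $y\in\mathsf L$.

**Proposition 5.3.** We have $m_\mu(\mathbf A\otimes\mathsf H\otimes\mathsf N)=\mathsf Y_\mu$.

*Proof.* Call the left side $\mathsf P$, and extend $\mathsf S$ linearly over $\zeta$. By Proposition 5.1 and Lemma 5.2, we have $\mathsf S(\mathsf Y_0[\zeta])\subset\mathsf P[\zeta]$.

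Conversely, let $x\in\mathbf A_\alpha$ and let $y$ be homogeneous. The polynomial $\mathsf S\big(e(x)\sigma_\zeta^{-1}(h)y\big)$ has degree at most $-\mu\cdot\alpha$. Its coefficient in that degree is $\pm e(x)hy_\mu$. Hence $\mathsf P\subset\mathsf Y_\mu$.

A product of two such top coefficients is a coefficient of $\mathsf S$ of the product, so it lies in $\mathsf P$. Thus $\mathsf P$ is a subalgebra. By (Y2), it contains generators of $\mathsf Y_\mu$. ∎

**Proposition 5.4.** Let $\mathbf A'\subset\mathbf A$ and $\mathsf N'\subset\mathsf L$ be graded subspaces. If $m_0$ is injective on $\mathbf A'\otimes\mathsf H\otimes\mathsf N'$, then so is $m_\mu$.

*Proof.* Suppose that $\sum_lx_l\otimes h_l\otimes y_l$ is killed by $m_\mu$. We may assume that the tensors $x_l\otimes y_l$ are linearly independent, and that $y_l$ is homogeneous of degree $-\beta_l$.

Take any state space of shift zero. Add incoming framings of dimension $-\mu$ and of a new weight $\eta$. The result has shift $\mu$. For the embedding $\kappa$ of Lemma 3.3(1), self-intersection gives, in dimension $\mathbf v$,
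$$\kappa^*h\,\kappa_*=(-\eta)^{-\mu\cdot\mathbf v}\,\sigma_\eta^{-1}(h)\,\gamma,\qquad\gamma=\prod_ic_{-1/\eta}(\mathsf V_i)^{-\mu_i}\in1+\eta^{-1}\mathsf H[[\eta^{-1}]].$$
Here $c_s$ denotes the Chern polynomial in the variable $s$.

Compose our relation with $\kappa^*$ on the left and $\kappa_*$ on the right, and apply Lemma 3.3(1). After dividing by $(-\eta)^{-\mu\cdot\mathbf v}$, we get
$$\sum_l(-\eta)^{\mu\cdot\beta_l}\,e(x_l)\,\sigma_\eta^{-1}(h_l)\,\gamma\,y_l=0 .$$
This holds on every state space of shift zero, and hence in $\mathsf Y_0((\eta^{-1}))$. Apply the injectivity of $m_0$ to each coefficient. We find $\sigma_\eta^{-1}(h_l)\gamma=0$ for all $l$. Since $\gamma$ is invertible, every $h_l$ vanishes. ∎

Propositions 5.1, 5.3 and 5.4 together give the following.

**Theorem 5.5.** For every $\mu\le0$, the map $m_\mu\colon\mathbf A\otimes\mathsf H\otimes\mathsf N\to\mathsf Y_\mu$ is bijective. In particular, $e$ embeds the algebra $\mathbf A$ in $\mathsf Y_\mu$.

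### 5.3. Example: the tripled Jordan quiver

Let $Q$ have one vertex and three loops, with the canonical cubic potential. The algebra $Y_\mu(\widehat{\mathfrak{gl}}_1)$ is defined in [COZZ2, §10.1] by generators $e_j,f_j,g_j,c_j$ and relations. It is proved there that a natural map $\varrho_\mu\colon Y_\mu(\widehat{\mathfrak{gl}}_1)\to\mathsf Y_\mu$ is surjective, and that $\varrho_0$ is bijective.

**Corollary 5.6.** The map $\varrho_\mu$ is an isomorphism for every $\mu\le0$.

*Proof.* Let $Y^+$ and $Y^-$ be the algebras presented by the $e_j$ and by the $f_j$ respectively, with their quadratic and cubic relations. Let $Y^0=K[g_j,c_j]$. These three algebras do not depend on $\mu$. The remaining relations show that multiplication
$$Y^+\otimes Y^0\otimes Y^-\to Y_\mu(\widehat{\mathfrak{gl}}_1)$$
is surjective. For $\mu=0$ it is bijective, by the triangular decomposition of [SV1] and the presentation of [AS].

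By its definition, $\varrho_\mu$ sends $g_j,c_j$ to nonzero multiples of the generators of $\mathsf H$. It sends $e_j$ to $\mathrm{ad}(\mathsf c)^je(b)$ and $f_j$ to $(-\mathrm{ad}\,\mathsf c)^jf(\xi)$. Here $b$ is minus the class of the origin in $M_1=\mathbb C^3$, and $\xi$ is restriction to the origin. Neither depends on $\mu$.

Thus $\varrho_0$ identifies $Y^+,Y^0,Y^-$ with a subspace $\mathbf A'\subset\mathbf A$, with $\mathsf H$, and with a subspace $\mathsf N'\subset\mathsf L$. The composite $Y^+\otimes Y^0\otimes Y^-\to\mathsf Y_\mu$ becomes $m_\mu$. It is injective for $\mu=0$, hence for all $\mu$ by Proposition 5.4. Therefore $\varrho_\mu$ is injective. ∎

## 6. Applications to quantum multiplication by divisors

In this section we compute the two-point correspondences as cycles, and compare them with the Casimir operators.

### 6.1. Two-point correspondences

We record curve classes by the degrees $\beta_i$ of the bundles $\mathsf V_i$. Put
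$$\mathsf Q_\beta=\mathrm{ev}_*[\overline M_{0,2}(X,\beta)]^{\rm vir}\in H^{\mathsf T,\rm BM}(X\times_{X_0}X).$$
By the divisor equation, the quantum multiplication of [COZZ2, §5.1] is
$$c_1(\lambda)\,\star=c_1(\lambda)\cup{}+\sum_{\beta>0}\beta(\lambda)z^\beta\,\mathsf Q_\beta .$$
The modified product $\widetilde\star$ multiplies $z^\beta$ by the sign with exponent
$$\beta\cdot\mathbf d_{\rm out}+(\beta|\mathbf v)+(\mathbf v|\beta)+|\beta||\mathbf v|\equiv\beta\cdot\mathbf d_{\rm out}+\chi(\beta,\mathbf v).\tag{6.1}$$

**Theorem 6.1.** If the framing is symmetric, then
$$\mathsf Q_\beta=\sum_{k\alpha=\beta,\ n_\alpha\ge2}\frac{(-1)^{(k-1)n_\alpha}}{k}\,[Z_\alpha].$$

*Proof.* Since $c_1(X)=0$ nonequivariantly, the virtual dimension is $\dim X-1$. A complete connected curve lies in a fiber of $\pi$, and $\pi$ is an isomorphism over $\{\ell=0\}$. So the class is supported over $\{\ell\ge1\}$. By Corollary 2.3, it is a linear combination of the $[Z_\alpha]$.

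Stable maps and their virtual classes are compatible with étale base change on $X_0$. We may therefore compute the coefficient of $[Z_\alpha]$ in the model of Lemma 2.2. Put $n=n_\alpha$.

If $n=1$, the model contains no complete curve. If $n\ge2$, complete curves lie in $L\times\mathbb P^{n-1}$, and a curve of degree $k$ has class $k\alpha$. The coefficient is then the invariant $\langle h^{n-1},h^{n-1}\rangle_{0,2,k}$ of $\mathrm{Tot}(\mathcal O_{\mathbb P^{n-1}}(-1)^n)$, where $h$ is the hyperplane class. By the multiple cover formula of [LLW, §3], this invariant is $(-1)^{(k-1)n}/k$. ∎

This identity of cycles involves no potential. It therefore holds on critical cohomology for every invariant function on $X_0$, before any localization.

### 6.2. Formula for arbitrary potentials

By definition [COZZ2, §4.10],
$$\mathrm{Cas}_{\alpha,\mu}=\lim_{\zeta\to\infty}(-\zeta)^{\mu\cdot\alpha}\,\mathsf S(\mathrm{Cas}_\alpha).$$
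Corollary 4.4 and Lemma 5.2 show that this limit is $\sum_se(b_s)f(b^s)$, acting on state spaces of shift $\mu$.

**Theorem 6.2.** Formula (1.2) holds on every state space of antidominant shift. If $n_\alpha\le1$, then $\mathrm{Cas}_{\alpha,\mu}$ acts on $\mathcal H(\mathbf v)$ as a scalar.

*Proof.* Write $\widetilde{\mathsf Q}_\beta$ for $\mathsf Q_\beta$ multiplied by the sign (6.1).

**Step 1.** Suppose $\mu=0$. For $\beta=k\alpha$, the exponent (6.1) is congruent to $k(n_\alpha+|\alpha|)$. Theorem 6.1 and Corollary 4.4 give
$$\beta(\lambda)\,\widetilde{\mathsf Q}_\beta=-\sum_{k\alpha=\beta,\ n_\alpha\ge2}\alpha(\lambda)(-1)^{k|\alpha|}\,\mathrm{Cas}_\alpha .\tag{6.2}$$
Summing the geometric series in $k$ gives (1.2). If $n_\alpha\le0$, then $Z_\alpha$ is empty. If $n_\alpha=1$, then $\mathrm{Cas}_\alpha$ is a scalar by Lemma 2.4.

**Step 2.** For general $\mu$, we use the limit argument of [COZZ2, §5.4], applied to $\varpi\colon\widetilde X\to X$. The numbers $n_\alpha$ are the same for $X$ and $\widetilde X$.

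The locus in $\overline M_{0,2}(\widetilde X,\beta)$ fixed by the scaling torus is $\overline M_{0,2}(X,\beta)$. Its virtual normal bundle is $R\Gamma(C,\mathcal E|_C)$, of rank $\operatorname{rk}\mathcal E+\mu\cdot\beta$. A correspondence $\Gamma$ pushed forward from $X\times X$ acts on $\widetilde X$ as $\kappa_*\Gamma\kappa^*$. Moreover, $\kappa^*\kappa_*=\mathrm{Eu}_\zeta$ is monic of degree $\operatorname{rk}\mathcal E$. Virtual localization [GP] therefore gives
$$\kappa^*\,\mathsf Q_\beta^{\widetilde X}\,\varpi^*=\zeta^{-\mu\cdot\beta}\big(\mathsf Q_\beta^X+O(\zeta^{-1})\big).$$
The signs (6.1) for $X$ and $\widetilde X$ differ by $(-1)^{\mu\cdot\beta}$. Hence
$$\widetilde{\mathsf Q}^X_\beta=\lim_{\zeta\to\infty}(-\zeta)^{\mu\cdot\beta}\,\kappa^*\,\widetilde{\mathsf Q}_\beta^{\widetilde X}\,\varpi^* .$$

Insert (6.2) for $\widetilde X$. The polynomial $\mathsf S(\mathrm{Cas}_\alpha)$ has degree at most $-\mu\cdot\alpha$. So the term with $\beta=k\alpha$ has limit zero unless $k=1$ or $\mu\cdot\alpha=0$. In those two cases it contributes $-\alpha(\lambda)(-1)^{k|\alpha|}\mathrm{Cas}_{\alpha,\mu}$. This proves (1.2).

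Finally, if $n_\alpha\le1$, then $\mathsf S(\mathrm{Cas}_\alpha)$ is a scalar by Step 1. So is $\mathrm{Cas}_{\alpha,\mu}$, which is one of its coefficients up to sign. ∎
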